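# Global propagation of regularity and the converse of Lempert's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the converse of Lempert's theorem is false. In every dimension $n\ge2$ there are strongly pseudoconvex domains with real algebraic boundary on which the Carathéodory and Kobayashi distances agree, the Kobayashi metric is smooth and every point is the center of a smooth Monge–Ampère exhaustion, but which are not biholomorphic to any $\mathbb C$-convex domain and cannot be exhausted by such domains. The examples come from a general theorem: Lempert's theory remains valid when complex lines are replaced by the geodesics of an arbitrary holomorphic connection. This also gives a biholomorphically invariant condition under which the regularity of one Monge–Ampère exhaustion propagates to the whole domain.

## 1. Introduction

For a domain $D\subset\mathbb C^n$, $n\geq 2$, let $c_D\le k_D\le\ell_D$ be the Carathéodory distance, the Kobayashi distance and the Lempert function, and let $\kappa_D$ be the Kobayashi metric. By Lempert's work ([Le1, Le2], see also [KW]), a smoothly bounded strongly linearly convex domain has the following properties.

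- **(L1)** $c_D=k_D=\ell_D$, and the Carathéodory and Kobayashi metrics agree.
- **(L2)** The extremal disc through two points, or through a point in a given direction, is unique up to parametrization. It is smooth up to the boundary and has a holomorphic left inverse.
- **(L3)** $\kappa_D$ is smooth off the zero section and its indicatrices are strongly convex.
- **(L4)** For every $p\in D$, the function $\tanh^2k_D(p,\cdot)$ is a Monge–Ampère exhaustion with center $p$, smooth up to the boundary.

Domains satisfying (L1) are called *Lempert domains*. The Finsler side of the theory led Spiro [Sp] to define *Lempert manifolds*. Their Kobayashi metric is a complete, smooth, strongly pseudoconvex Finsler metric, whose exponential maps are diffeomorphisms taking complex lines to totally geodesic complex curves of curvature $-4$.

Extending a result of Pang [Pa], Patrizio and Spiro [PS] showed that if (L4) holds at one point, then it holds at nearby points. They pointed out the lack of explicit domains with smooth Kobayashi metric beyond those covered by Lempert's work, and they asked for invariant conditions forcing (L4) at every point.

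Behind this lies the question whether these properties characterize complex convexity up to biholomorphism. Recall that a domain is *$\mathbb C$-convex* if its nonempty intersections with complex lines are connected and simply connected. The symmetrized bidisc is a Lempert domain with no convex model [AY, Co, Ed1], but it is $\mathbb C$-convex [NPZ1] and is exhausted by strongly linearly convex domains [PZ]. The tetrablock, the pentablock and the hexablock are also $\mathbb C$-convex Lempert domains [EKZ, Zw, Ed3]. The extensions of Lempert's theorem in [Ja, Ed2, Gu] proceed by strongly linearly convex exhaustion. Lempert domains that are not linearly convex in their natural coordinates appear in [KZ]. We know of no strongly pseudoconvex Lempert domain, and no Lempert manifold, for which all $\mathbb C$-convex models have been excluded.

Our first result answers the question of Patrizio and Spiro.

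**Theorem 1.1.** *Let $D=\{\rho<0\}\subset\mathbb C^n$ be a smoothly bounded domain with a Monge–Ampère exhaustion that is smooth up to the boundary. Suppose that there are functions $\Gamma^l_{jk}$, holomorphic on $D$ and continuous on $\overline D$, such that on $\partial D$*

$$\Big|\sum_{j,k}\Big(\rho_{jk}-\sum_l\Gamma_{jk}^l\rho_l\Big)v_jv_k\Big|<\sum_{j,k}\rho_{j\bar k}v_j\bar v_k\qquad\text{whenever } v\neq0,\ \sum_j\rho_jv_j=0. \tag{1.1}$$

*Then $D$ satisfies (L1)–(L4) and is a Lempert manifold. If (1.1) holds on all of $\overline D$, the existence of an exhaustion need not be assumed.*

For $\Gamma=0$, inequality (1.1) is Lempert's hypothesis. A change of coordinates produces a flat connection $\Gamma$, whereas here the curvature of $\Gamma$ is arbitrary. This freedom gives new domains.

**Theorem 1.2.** *For every $n\ge2$ there is a bounded strongly pseudoconvex domain $D\subset\mathbb C^n$ with smooth real algebraic boundary which satisfies (L1)–(L4) and is a Lempert manifold, and such that:*

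1. *$D$ is not biholomorphic to a $\mathbb C$-convex domain, bounded or not;*
2. *$D$ is not a holomorphic retract of a convex domain of any dimension;*
3. *$D$ is not an increasing union of domains of these two kinds.*

*These properties persist under smooth $C^2$-small perturbations of $D$. In $\mathbb C^2$ one can take, for $\varepsilon>0$ small and then $m$ large, the domain*

$$(1+|z_1|^2)^m+(1+|z_2|^2)^m+\big(1+\tfrac12|z_1+z_2|^2\big)^m+\big(1+\tfrac12|z_1-z_2+\varepsilon z_1^2|^2\big)^m<2^m .$$

As $m\to\infty$ these domains increase to an analytic polyhedron, whose four faces determine a planar $4$-web. The leaves of any $4$-web are geodesics of a holomorphic connection, so Theorem 1.1 can be applied. On the other hand, $\mathbb C$-convex models would straighten all the leaves, which is impossible for this web.

The paper is organized as follows. In §2 we give the definitions and state a more precise form of Theorem 1.1. In §3 we construct supporting hypersurfaces from the geodesics of the connection. In §4 we study stationary discs. The left inverses and a priori estimates there follow Lempert's method, but we deform the disc inside a fixed domain instead of deforming the domain. Theorem 1.1 is proved in §5 and Theorem 1.2 in §6.

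## 2. Convexity with respect to a holomorphic connection

### 2.1. $\Gamma$-convex functions and support kernels

Let $\Delta$ be the unit disc, with $k_\Delta(0,r)=\operatorname{artanh}r$. For $a,b\in\mathbb C^n$ put $a\cdot b=\sum a_jb_j$. For a function $\rho$ write $\partial\rho=(\rho_1,\dots,\rho_n)$ for its holomorphic gradient, $\rho''=(\rho_{jk})$, $H_\rho=(\rho_{j\bar k})$, and $\mathcal L\rho(v)=v\cdot H_\rho\bar v$.

A *holomorphic connection* on $\overline D$ is a family of symmetric bilinear maps $\Gamma_z:\mathbb C^n\times\mathbb C^n\to\mathbb C^n$, holomorphic in $z\in D$ and continuous on $\overline D$. We set

$$\nabla^2\rho(v)=\rho''(v,v)-\partial\rho\cdot\Gamma(v,v).$$

**Definition 2.1.** A real function $\rho$ is *$\Gamma$-convex* at a point if $|\nabla^2\rho(v)|<\mathcal L\rho(v)$ there for all $v\ne0$ with $\partial\rho\cdot v=0$. The boundary $\partial D$ is *$\Gamma$-convex* if one, and hence every, defining function is $\Gamma$-convex on $\partial D$.

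A $\Gamma$-convex boundary is strongly pseudoconvex. The notion does not depend on coordinates when $\Gamma$ is transformed as a connection. By Fefferman's extension theorem, the existence of such a $\Gamma$ is therefore a biholomorphic invariant of smoothly bounded strongly pseudoconvex domains.

**Definition 2.2.** A *support kernel* for $D=\{\rho<0\}$ is a $\mathbb C^n$-valued map $L$, holomorphic near $\overline D\times\overline D$, such that $L(p,z)=z-p+O(|z-p|^2)$ and

$$\partial\rho(p)\cdot L(p,z)\ne0\qquad\text{for }p\in\partial D,\ z\in\overline D\setminus\{p\}. \tag{2.1}$$

### 2.2. Monge–Ampère exhaustions

A *Monge–Ampère exhaustion with center $p$* is a continuous function $\tau:\overline D\to[0,1]$ with $\tau^{-1}(1)=\partial D$ and $\tau\asymp|z-p|^2$, which is smooth on the blow-up of $\overline D$ at $p$ and satisfies

$$dd^c\tau>0,\qquad dd^c\log\tau\ge0,\qquad(dd^c\log\tau)^n=0\qquad\text{on }D\setminus\{p\}.$$

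In polar coordinates,

$$\tau(p+x)=\sigma(x)+|x|^3\,b(|x|,x/|x|), \tag{2.2}$$

where $b$ is smooth, $\sigma$ is smooth and positive off $0$, and $\sigma(\lambda x)=|\lambda|^2\sigma(x)$. Let $S=\{\sigma=1\}$. Patrizio's circular representation ([Pt], [PS, §2.2]) provides holomorphic discs $f_v$, smooth in $(v,\zeta)\in S\times\overline\Delta$, such that

$$\begin{gathered}f_v(0)=p,\qquad f_v'(0)=v,\qquad \tau(f_v(\zeta))=|\zeta|^2,\\ (v,r)\mapsto f_v(r)\ \text{ is a diffeomorphism }\ S\times(0,1]\to\overline D\setminus\{p\}.\end{gathered} \tag{2.3}$$

### 2.3. Statement of the main result

**Theorem 2.3.** *Let $D\subset\mathbb C^n$, $n\ge 2$, be a smoothly bounded domain whose boundary is $\Gamma$-convex for a holomorphic connection $\Gamma$. The following are equivalent:*

- *(a) some defining function of $D$ is $\Gamma$-convex at every point of $\overline D$;*
- *(b) $D$ has a support kernel;*
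- *(c) every point of $D$ is the center of a Monge–Ampère exhaustion;*
- *(d) some point of $D$ is the center of a Monge–Ampère exhaustion.*

*If they hold, then $D$ satisfies (L1)–(L4) and is a Lempert manifold.*

This contains Theorem 1.1. Strongly linearly convex domains are the case $\Gamma=0$, $L(p,z)=z-p$.

## 3. The geodesics of a holomorphic connection

**Proposition 3.1.** *Condition (a) implies condition (b).*

*Proof.* On a strongly pseudoconvex domain, holomorphic functions continuous up to the boundary are uniform limits of functions holomorphic near the closure (Henkin, Kerzman, Lieb; see [Ra]). Since $\Gamma$-convexity is an open condition, we may assume that $\Gamma$ is holomorphic and $\rho$ is $\Gamma$-convex on a slightly larger strongly pseudoconvex domain $X=\{\rho<\delta\}$, with $\rho:X\to(-\infty,\delta)$ proper. All critical points of $\rho$ are nondegenerate minima. Hence there is exactly one, say $o$, and $X$ is contractible.

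We shall show that two distinct points of $X$ lie on a unique geodesic.

*Step 1: the space of geodesics.* The nonconstant holomorphic solutions of $\gamma''+\Gamma(\gamma',\gamma')=0$ lift, through $(\gamma,[\gamma'])$, to a nonsingular holomorphic foliation by curves of $Y=X\times\mathbb P^{n-1}$. Its leaves are immersed in $X$, and

$$(\rho\circ\gamma)_{t\bar t}=\mathcal L\rho(\gamma'),\qquad(\rho\circ\gamma)_{tt}=\nabla^2\rho(\gamma').$$

So every critical point of $\rho$ on a leaf is a nondegenerate minimum. These points form a closed real submanifold $\Sigma=\{(z,[v]):\partial\rho(z)\cdot v=0\}$, transversal to the leaves. By the Morse lemma with parameters, near each point of $\Sigma$ there are smooth coordinates $(s,t)\in\Sigma\times\mathbb C$ in which the plaques are $\{s=\text{const}\}$ and $\rho=\rho(s)+|t|^2$.

Consider the downward gradient flow of $\rho$ along the leaves. The sublevel sets of $\rho$ in $Y$ are compact. Hence each trajectory enters one of these coordinate boxes, and then converges within its plaque to a point of $\Sigma$. The limit map $\pi:Y\to\Sigma$ is a smooth submersion. It is locally constant on leaves, and $\pi(x)$ lies on the leaf of $x$, so its fibers are exactly the leaves. In particular:

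- on each leaf, $\rho$ has a single critical point, which is its strict global minimum;
- the flow gives a deformation retraction of $Y$ onto $\Sigma$ preserving every leaf.

*Step 2: the endpoint map has degree one.* Let $G=\{(x,y)\in Y\times Y:\pi(x)=\pi(y)\}$. This is a closed connected submanifold of $Y\times Y$. It is complex, of dimension $2n$, because holonomy maps are holomorphic. The projection $E:G\to X\times X$ is proper.

Let $G_0\subset G$ be the diagonal. A neighborhood of $G_0$ is parametrized by triples $(p,[v],\xi)$ with $\xi\in\mathbb Cv$ small, and there $E=(p,\exp_p\xi)$. Thus near $G_0$ the map $E$ is the blow-up of the diagonal of $X\times X$.

Every point of $Y$ over $o$ belongs to $\Sigma$, so $E^{-1}(o,o)\subset G_0$. By properness, an off-diagonal point near $(o,o)$ has exactly one preimage. Therefore $E$ is a proper modification, and its fibers are connected by Zariski's main theorem. Since $G_0\cap E^{-1}(p,p)$ is open and closed in $E^{-1}(p,p)$, the preimage of the diagonal is $G_0$.

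*Step 3: the other fibers are points.* Otherwise some fiber $E^{-1}(p,q)\subset\mathbb P^{n-1}\times\mathbb P^{n-1}$, with $p\ne q$, contains a compact irreducible curve $C$. Let $G_p$ be the manifold of pairs $(x,y)\in G$ with $x$ over $p$. Applying the retraction of Step 1 to $y$, we see that the first projection $\operatorname{pr}:G_p\to\mathbb P^{n-1}$ is a homotopy equivalence.

The divisor $Z=G_0\cap G_p$ is a section of $\operatorname{pr}$ with normal bundle $\mathcal O(-1)$. Hence $c_1(\mathcal O(Z))=\operatorname{pr}^*c_1(\mathcal O(-1))$. As $C\cap Z=\emptyset$, the map $\operatorname{pr}$ is constant on $C$. Then $C$ lies in one leaf and projects to the single point $q$. This is impossible, because leaves are immersed in $X$.

*Step 4: the kernel.* We have shown that $E$ is biholomorphic off $G_0$. For $p\ne z$, the tangent line at $p$ to the geodesic through $p$ and $z$ thus defines a holomorphic line subbundle of the trivial bundle $\mathbb C^n$. Near the diagonal it is spanned by $\exp_p^{-1}z$. Extend it across the diagonal, as an abstract line bundle, by declaring this section to be a frame.

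Since $X\times X$ is Stein and contractible, this bundle is trivial. A global frame gives a holomorphic map $L:X\times X\to\mathbb C^n$ which spans the tangent line off the diagonal, and which equals $a(p,z)\exp_p^{-1}z$ near the diagonal, with $a\neq0$. Dividing by $a(p,p)$ gives the required normalization.

Finally, suppose that $p\in\partial D$, $z\ne p$ and $\partial\rho(p)\cdot L(p,z)=0$. Then $p$ is the critical point of $\rho$ on the geodesic through $p$ and $z$. So $\rho(z)>\rho(p)=0$, which proves (2.1). $\square$

## 4. Stationary discs

In this section $\partial D$ is $\Gamma$-convex, and $\rho$ is a defining function that is strictly plurisubharmonic near $\overline D$. Fix $\alpha\in(0,\frac12)$.

### 4.1. Jacobi fields

The conormal manifold $N=\{(z,\lambda\,\partial\rho(z)):z\in\partial D,\ \lambda>0\}$ is totally real in $\mathbb C^{2n}$, of dimension $2n$ [We, Tu]. A *stationary pair* consists of holomorphic maps $f:\Delta\to D$ and $g:\Delta\to\mathbb C^n$, of class $C^\alpha(\overline\Delta)$, such that on $\partial\Delta$

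$$f(\zeta)\in\partial D,\qquad g(\zeta)=\zeta\lambda(\zeta)\,\partial\rho(f(\zeta)),\qquad\lambda(\zeta)>0. \tag{4.1}$$

A holomorphic map that extends continuously to a boundary arc, and maps it into a smooth totally real submanifold, is smooth up to that arc [Ch]. Applied to $(f,g/\zeta)$, this shows that $f,g\in C^\infty(\overline\Delta)$. The function $g\cdot f'$ is real on $\partial\Delta$, hence constant, and it is positive by the Hopf lemma. We call the pair *normalized* if $g\cdot f'=1$.

A *Jacobi field* along a normalized pair is a holomorphic solution $(u,w)$ of the linearization of (4.1):

$$\operatorname{Re}(\partial\rho\cdot u)=0,\qquad w/\zeta=\mu\,\partial\rho+\lambda(\rho''u+H_\rho\bar u),\qquad\mu\ \text{real},\quad\text{on }\partial\Delta. \tag{4.2}$$

Jacobi fields are smooth on $\overline\Delta$, by regularity for linear Riemann–Hilbert problems. The next lemma plays the role of Pang's coercivity condition [Pa].

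**Lemma 4.1.** *Let $(u,w)$ be a Jacobi field with $u(0)=0$. Then $g\cdot u=ia\zeta$ for some $a\in\mathbb R$. If $a=0$ and $u\not\equiv0$, then the holomorphic function*

$$Q=\zeta^{-1}\big(w\cdot u-g\cdot\Gamma_f(u,u)\big)$$

*has positive real part on $\Delta$. In this case $u'(0)\ne0$, and $u$ has no zero in $\overline\Delta\setminus\{0\}$.*

*Proof.* The holomorphic function $g\cdot u/\zeta$ is imaginary on $\partial\Delta$, hence constant. If it vanishes, then $\partial\rho\cdot u=0$ on $\partial\Delta$, and (4.2) gives

$$Q=\lambda\big(\mathcal L\rho(u)+\nabla^2\rho(u)\big)\qquad\text{on }\partial\Delta. \tag{4.3}$$

The real part is positive wherever $u\neq0$, so $\operatorname{Re}Q>0$ on $\Delta$. This excludes zeros of $u$ in $\Delta\setminus\{0\}$. It also gives $u'(0)\neq0$, because $Q(0)=w(0)\cdot u'(0)$.

Suppose that $u(\zeta_0)=0$ with $|\zeta_0|=1$. By (4.3), $|Q|\le C|\zeta-\zeta_0|^2$ on $\partial\Delta$. The maximum principle for $Q/(\zeta-t\zeta_0)^2$, with $t\downarrow1$, extends this bound to $\Delta$. This contradicts the Hopf lemma for $\operatorname{Re}Q$. $\square$

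### 4.2. The manifold of stationary pairs

Let $\mathcal M$ be the set of normalized stationary pairs for which the loop $f|_{\partial\Delta}$ is contractible in $\partial D$. We give it the $C^\alpha$ topology.

**Proposition 4.2.** *$\mathcal M$ is a nonempty manifold of dimension $4n-1$, and the evaluation map on $\mathcal M\times\overline\Delta$ is smooth. The map*

$$\Theta:\mathcal M\times(0,\infty)\to D\times(\mathbb C^n\setminus\{0\}),\qquad\Theta(f,g,t)=(f(0),tf'(0)),$$

*is a local diffeomorphism.*

*Proof.* Condition (4.2) says that $(u,w)(\zeta)$ belongs to a maximal totally real subspace $T_\zeta\subset\mathbb C^{2n}$. If $T_\zeta$ has a real frame whose determinant has winding number $d$, this Riemann–Hilbert problem is Fredholm of index $2n+2d$ in every space $C^{k,\alpha}$ (see [Gl]).

Choose a smooth frame $e_2,\dots,e_n$ of $\ker g$ over $\overline\Delta$. A real frame of $T_\zeta$ is given by $(0,g)$, a vector $(i\zeta f',*)$, and

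$$X_j=\big(e_j,\ \zeta\lambda(\rho''e_j+H_\rho\bar e_j)\big),\qquad Y_j=\big(ie_j,\ i\zeta\lambda(\rho''e_j-H_\rho\bar e_j)\big),\qquad j\geq 2.$$

Note that $X_j+iY_j=(0,2\zeta\lambda H_\rho\bar e_j)$. Use the basis $f',e_2,\dots,e_n$ for $u$ and the dual basis for $w$. The determinant is then a constant multiple of $\zeta^n\lambda^{n-1}\det(e_k\cdot H_\rho\bar e_j)$. So $d=n$ and the index is $4n$.

For any Jacobi field, the mean value of $g\cdot u/\zeta$ on $\partial\Delta$ is imaginary. Hence the map $J(u,w)=(u(0),u'(0))$ takes values in the real hyperplane

$$\Pi=\{(u_0,u_1):\operatorname{Re}(g'(0)\cdot u_0+g(0)\cdot u_1)=0\}.$$

If $J(u,w)=0$, then $u\equiv0$ by Lemma 4.1. In that case $w=(\mu/\lambda)g$ on $\partial\Delta$. The real function $\mu/\lambda=w\cdot f'$ extends holomorphically, so it is constant. Thus $\ker J=\mathbb R(0,g)$, and the space of Jacobi fields has dimension at most $4n$. Comparing with the index, we find that the linearized problem is surjective and that $J$ maps onto $\Pi$.

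By the implicit function theorem, the solutions of (4.1) near $(f,g)$ form a manifold of dimension $4n$, the same in each $C^{k,\alpha}$. These discs lie in $D$ by the maximum principle for $\rho\circ f$. Normalization removes the direction $(0,g)$. Since $(0,f'(0))\notin\Pi$, the map $\Theta$ is a local diffeomorphism.

It remains to find one element of $\mathcal M$, for which we use small discs near the boundary (compare [Hu]). In suitable holomorphic coordinates at a boundary point, the functions $\delta^{-2}\rho(\delta^2z_1,\delta z')$ converge in $C^\infty_{\rm loc}$ to $\rho_0=2\operatorname{Re}z_1+|z'|^2$ as $\delta\to0$. For $\rho_0$, the pair

$$f=(-\tfrac12,\zeta,0,\dots,0),\qquad g=(\zeta,1,0,\dots,0)$$

is stationary and normalized. The argument above applies to it with $\Gamma=0$, so it persists for small $\delta$. Return to the original coordinates, transforming $g$ as a covector, and normalize. We obtain a stationary pair for $D$ whose boundary loop is small, hence contractible. $\square$

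### 4.3. Left inverses and compactness

Assume now that $D$ has a support kernel $L$.

**Lemma 4.3.** *For each $(f,g)\in\mathcal M$ there is a holomorphic function $F:D\to\Delta$ with $F\circ f=\operatorname{id}$ and $(\partial F)\circ f=g$. Moreover, $f$ is the only holomorphic map $\varphi:\Delta\to D$ with $F\circ\varphi=\operatorname{id}$.*

*Proof.* Put $\Psi(\zeta,z)=g(\zeta)\cdot L(f(\zeta),z)$. For $z\in D$, the function $p\mapsto\partial\rho(p)\cdot L(p,z)$ has no zero on $\partial D$, and $f|_{\partial\Delta}$ is contractible in $\partial D$. By (4.1), $\Psi(\cdot,z)$ therefore has winding number one on $\partial\Delta$. Let $F(z)$ be its unique zero in $\Delta$. Then $F$ is holomorphic and $F\circ f=\operatorname{id}$. At $z=f(\zeta)$ we have $\Psi_\zeta=-g\cdot f'=-1$ and $\Psi_z=g$, so $\partial F=g$ there.

If $F\circ\varphi=\operatorname{id}$, then $\Psi(\zeta,\varphi(\zeta))\equiv0$. Passing to radial limits and using (2.1), we get $\varphi=f$ almost everywhere on $\partial\Delta$. $\square$

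By the Schwarz lemma, $f$ is an isometry for the Carathéodory and Kobayashi distances and metrics. It is also the unique extremal disc for any two of its points and for any of its tangent vectors. Since $f$ determines $g$, the map $\Theta$ is injective, and $\kappa_D\circ\Theta=t$.

**Lemma 4.4.** *For each compact $K\subset D$, the set $\{(f,g)\in\mathcal M:f(0)\in K\}$ is compact.*

*Proof.* All constants below depend only on $D$ and $K$. Let $d(z)$ be the distance to $\partial D$. We use the standard estimates [JP]

$$k_D(z_0,z)\le C-\tfrac12\log d(z)\quad(z_0\in K),\qquad\kappa_D(z;v)\ge c|v|\,d(z)^{-1/2}.$$

The first gives $d(f(\zeta))\le C(1-|\zeta|)$, because $f$ is an isometry. The reverse inequality follows from the Hopf lemma for $\rho\circ f$, since $f$ maps a fixed disc around $0$ into a fixed compact subset of $D$. The second estimate now gives

$$|f'(\zeta)|\le C(1-|\zeta|)^{-1/2}. \tag{4.4}$$

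By the Hardy–Littlewood theorem, $f$ is bounded in $C^{1/2}$. The Schwarz lemma gives $|\partial F|\le(1-|F|^2)/d$, so $|g|\le C$.

Fix $\zeta_0\in\partial\Delta$. On an arc $I$ of fixed length centered at $\zeta_0$, some component $b=\zeta\rho_j(f)$ is bounded away from zero. By Privalov's theorem there is a holomorphic function $a$, bounded in $C^{1/2}(\overline\Delta)$, such that $e^ab$ is real on $I$. Then $e^ag_j$ is bounded on $\Delta$ and equals the real function $\lambda e^ab$ on $I$. By reflection it is uniformly Lipschitz on the middle half of $I$. It follows that $\lambda$, and hence $g$, is bounded in $C^{1/2}$, and that

$$\lambda(\zeta)\le C(\eta+|\zeta-\zeta_0|)\quad\text{on }\partial\Delta,\qquad\text{where }\eta=\lambda(\zeta_0).$$

Thus $|g(\zeta)|\le C|\zeta-(1+\eta)\zeta_0|$ on $\partial\Delta$, and so on $\Delta$. If $\eta<1$, evaluating $g\cdot f'=1$ at $(1-\eta)\zeta_0$ and using (4.4) gives $1\le C\eta^{1/2}$. Hence $\lambda\ge c>0$.

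By the Ascoli–Arzelà theorem, every sequence of such pairs has a subsequence converging in $C^\alpha$. The estimates above show that the limit belongs to $\mathcal M$. $\square$

By Lemma 4.4 the image of $\Theta$ is closed. It is also open and nonempty, and $\Theta$ is injective. This proves:

**Corollary 4.5.** *If $D$ has a support kernel, then $\Theta$ is a diffeomorphism. In particular, $\kappa_D$ is smooth off the zero section and equals the Carathéodory metric.*

## 5. The proof of Theorem 2.3

### 5.1. Convexity of the level sets

**Lemma 5.1.** *Let $\partial D$ be $\Gamma$-convex. Let $\tau$ be smooth on $\overline D\setminus\{p\}$ and of the form (2.2). Suppose that $(f_v,g_v)_{v\in S}$ is a smooth family of normalized stationary pairs satisfying (2.3) and*

$$\partial\log\tau\,(f_v(\zeta))=g_v(\zeta)/\zeta. \tag{5.1}$$

*Then $\tau$ is $\Gamma$-convex on $\overline D\setminus\{p\}$, and the real Hessian of $\sigma$ is positive definite off the origin.*

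*Proof.* Put $U=\log\tau$. Let $0<r<1$, and let $\xi\ne0$ be a complex tangent vector to $\{\tau=r^2\}$ at $f_v(r)$. By (2.3), $\xi=u(r)$ for a Jacobi field $(u,w)$ obtained by varying $v$. We have $u(0)=0$ and $g_v(r)\cdot u(r)=0$, so Lemma 4.1 applies with $a=0$. Differentiating (5.1) gives $w(r)/r=U''\xi+H_U\bar\xi$. Therefore

$$\mathcal LU(\xi)+\operatorname{Re}\nabla^2U(\xi)=\operatorname{Re}Q(r)>0.$$

Replacing $\xi$ by $e^{i\theta}\xi$ proves $\Gamma$-convexity in $D\setminus\{p\}$. On $\partial D$ it holds by hypothesis.

Letting $\zeta\to0$ in (5.1) gives $\partial\sigma(v)=g_v(0)$. Let $\xi\ne0$ be complex tangent to $S$ at $v$, and vary $v$ in the direction $\xi$. Again $a=0$, and

$$\mathcal L\sigma(\xi)+\operatorname{Re}\sigma''(\xi,\xi)=\operatorname{Re}Q(0)>0.$$

Finally, $\partial\sigma(\lambda v)=\bar\lambda\,\partial\sigma(v)$. So the real Hessian is positive on $\mathbb Cv$, and this line is orthogonal to the complex tangent space with respect to the Hessian. $\square$

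### 5.2. From a support kernel to (L1)–(L4)

Assume (b) and fix $p\in D$. Let $S=\{\kappa_D(p;\cdot)=1\}$. Corollary 4.5 gives a smooth family $(f_v,g_v)\in\mathcal M$, $v\in S$, with $f_v(0)=p$ and $f_v'(0)=v$. By uniqueness, $f_{e^{i\theta}v}(\zeta)=f_v(e^{i\theta}\zeta)$.

Consider $R(v,r)=f_v(r)$ on $S\times(0,1]$. A vector in the kernel of $dR$ gives a relation $u(r)+sf_v'(r)=0$, where $s$ is real and $(u,w)$ is a Jacobi field with $u(0)=0$. Pairing with $g_v(r)$ yields $iar+s=0$. So $a=s=0$ and $u(r)=0$, and Lemma 4.1 gives $u\equiv0$. Thus $R$ is a local diffeomorphism, also at the boundary.

On $S\times(0,1)$ we have $r=\tanh k_D(p,R(v,r))$. Hence $R$ maps this set properly into $D\setminus\{p\}$, and it is injective there by Lemma 4.3. So $R$ is a diffeomorphism of the interiors. Being a local diffeomorphism at the boundary, it is a diffeomorphism onto $\overline D\setminus\{p\}$. Every point of $D$ thus lies on some $f_v$, and Lemma 4.3 gives (L1) and (L2).

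Let $\tau=\tanh^2k_D(p,\cdot)$, so that (2.3) holds. Since $f_v(\zeta)=p+\zeta(v+O(\zeta))$ smoothly in $(v,\zeta)$, the discs define a diffeomorphism of $(S\times\overline\Delta)/S^1$ onto the blow-up of $\overline D$ at $p$. Hence $\tau$ is smooth on the blow-up, and (2.2) holds with $\sigma=\kappa_D(p;\cdot)^2$.

By (L1), $\log\tau$ is the supremum of $\log|F|^2$ over holomorphic $F:D\to\Delta$ with $F(p)=0$. It is therefore plurisubharmonic. It is harmonic along the punctured discs $f_v$, so $(dd^c\log\tau)^n=0$.

Let $F_v$ be the left inverse of $f_v$. Then $\tau\ge|F_v|^2$, with equality on $f_v(\Delta)$. The first derivatives of the two sides agree there, which is (5.1). Lemma 5.1 now gives (L3), and shows that $\mathcal L\log\tau$ is positive on the complex tangent spaces of the level sets. Consequently $dd^c\tau>0$. This proves (L4), and hence (c).

The curves $t\mapsto f_v(\tanh t)$ have unit speed and minimize length. They are therefore the geodesics of the strongly convex Finsler metric $\kappa_D$, and $\exp_p(tv)=f_v(\tanh t)$. So $\kappa_D$ is complete, and $\exp_p$ is a diffeomorphism (of class $C^1$ at the origin, as usual in Finsler geometry). It maps complex lines onto isometrically embedded Poincaré discs. Thus $D$ is a Lempert manifold.

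### 5.3. From one center to a $\Gamma$-convex defining function

We have proved (a)$\Rightarrow$(b)$\Rightarrow$(c), and (c)$\Rightarrow$(d) is trivial. Assume (d), and take $\tau$ and $f_v$ as in §2.2.

Define $g_v$ by (5.1). The function $\log\tau$ is plurisubharmonic, and harmonic along $f_v$, so $f_v'$ lies in the kernel of its Levi form. Hence $g_v$ is holomorphic on $\Delta\setminus\{0\}$. It is bounded by (2.2), so it extends across $0$. Differentiating $\tau\circ f_v=|\zeta|^2$ gives $g_v\cdot f_v'=1$. Thus Lemma 5.1 applies, and it only remains to smooth $\tau$ at $p$.

By Lemma 5.1 and (2.2), the real Hessian of $\tau$ is uniformly positive near $p$, while $\partial\tau=O(|z-p|)$. So on a small punctured ball $B$ around $p$, both $\tau$ and $|z-p|^2$ satisfy $|\nabla^2(\cdot)|<\mathcal L(\cdot)$ on *all* nonzero vectors. This property is preserved by regularized maxima.

Choose $c>0$ with $c|z-p|^2\le\tau/2$. For small $\eta>0$, a regularized maximum $\tilde\tau$ of $\tau$ and $\eta+c|z-p|^2$ equals the second function near $p$, and equals $\tau$ outside a smaller ball. Then $\tilde\tau-1$ satisfies (a). This completes the proof of Theorem 2.3. $\square$

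## 6. Lempert domains with no $\mathbb C$-convex model

### 6.1. The domains associated with a $4$-web

A *$4$-web* at $0\in\mathbb C^2$ is the collection of level curves of four holomorphic germs $H_1,\dots,H_4$, vanishing at $0$, with pairwise independent differentials. It is *linearizable* if some local biholomorphism at $0$ maps all these curves into straight lines. We may assume that $H_1=z_1$, $H_2=z_2$ and $|\partial H_j(0)|=1$.

For small $\varepsilon>0$ put $h_j(z)=\varepsilon^{-1}H_j(\varepsilon z)$. For $(z,w)\in\overline\Delta^2\times\mathbb C^{n-2}$ put

$$\psi=\big(1+\tfrac1{32}|z|^2\big)|w|^2,\qquad q_j=|h_j(z)|^2+\psi,\qquad\rho_m=\sum_{j=1}^4(1+q_j)^m-2^m.$$

For $m\ge3$, the sets $D_m=\{\rho_m<0\}$ are relatively compact in

$$\mathcal P=\{q_1<1,\dots,q_4<1\}$$

and increase to $\mathcal P$.

**Proposition 6.1.** *For all sufficiently small $\varepsilon$ and all $m\ge3$, the set $D_m$ is a smoothly bounded domain satisfying condition (a) of Theorem 2.3.*

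*Proof.* The constants below are independent of $\varepsilon$ and $m$. Put $\lambda_j=m(1+q_j)^{m-1}$ and $\Lambda=\sum\lambda_j$. At a given point, relabel the functions so that $\lambda_1\ge\dots\ge\lambda_4>0$.

Then $|h_1|^2\ge|z|^2/2$. Since $\partial h_j\cdot z=h_j+O(\varepsilon|z|^2)$, the radial derivative of $\rho_m$ is at least $\lambda_1(1-C\varepsilon)|z|^2+2\Lambda|w|^2$. So $D_m$ is star-shaped with smooth boundary.

We use the classical connection of a $4$-web [BB, He]. Let $V_j=(\partial_2h_j,-\partial_1h_j)$, so that $\partial h_j\cdot v=\det(V_j,v)$. By interpolation there is a unique cubic form $T$ on $\mathbb C^2$, holomorphic in $z$, with $T(V_j)=h_j''(V_j,V_j)$ for $j=1,\dots,4$. Put

$$\Gamma(v,v)=\tfrac13\big(-\partial T/\partial v_2,\ \partial T/\partial v_1\big).$$

Then $\det(v,\Gamma(v,v))=T(v)$, so $\nabla^2h_j(V_j)=0$. Hence there are linear forms $\alpha_j$ with

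$$\nabla^2h_j(v)=(\partial h_j\cdot v)\,\alpha_j(v),\qquad\Gamma=O(\varepsilon),\quad\alpha_j=O(\varepsilon).$$

Extend $\Gamma$ trivially in the variables $w$.

Let $(v,\eta)\in\mathbb C^2\times\mathbb C^{n-2}$ be a nonzero vector annihilated by $\partial\rho_m$. Put

$$t_j=\bar h_j\,\partial h_j\cdot v,\qquad s=\partial\psi\cdot(v,\eta),\qquad W=|\eta|^2+|w|^2|v|^2.$$

Thus $\sum\lambda_jt_j=-\Lambda s$. The terms containing the second derivative of $(1+q)^m$ contribute at least as much to $\mathcal L\rho_m$ as to $|\nabla^2\rho_m|$. Therefore

$$\mathcal L\rho_m-|\nabla^2\rho_m|\ \ge\ \sum\lambda_j|\partial h_j\cdot v|^2+\Lambda\big(\mathcal L\psi-|\nabla^2\psi|\big)-\Big|\sum\lambda_jt_j\alpha_j(v)\Big|. \tag{6.1}$$

The first term is at least $c\lambda_2|v|^2$, because any two of the $\partial h_j$ are independent. For the second, $|z|\le\sqrt2$ gives

$$\mathcal L\psi-|\psi''|\ge|\eta|^2+\tfrac1{32}|w|^2|v|^2-\tfrac18|z||w||v||\eta|\ge\tfrac1{64}W,$$

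while $|\partial\psi\cdot\Gamma|\le C\varepsilon W$. For the third, we use the tangency condition to eliminate the largest weight:

$$\sum\lambda_jt_j\alpha_j=\sum_{j\ge2}\lambda_jt_j(\alpha_j-\alpha_1)-\Lambda s\,\alpha_1 .$$

Since $|s||v|\le CW$, its modulus is at most $C\varepsilon(\lambda_2|v|^2+\Lambda W)$. So the right side of (6.1) is at least $(c-C\varepsilon)(\lambda_2|v|^2+\Lambda W)$, which is positive for small $\varepsilon$. $\square$

Fix such an $\varepsilon$, and let $P\subset\mathbb C^2$ be the slice $\mathcal P\cap\{w=0\}$. It is star-shaped, hence connected. The vectors $\partial H_j(0)$ have length one and are pairwise independent. So, for $\varepsilon$ small, near $\overline{\partial H_j(0)}$ there is a point $b_j\in\partial P$ with $|h_j(b_j)|=1$ and $|h_i(b_j)|<1$ for $i\neq j$. Near $b_j$ we have $P=\{|h_j|<1\}$.

### 6.2. The obstruction to $\mathbb C$-convexity

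The next lemma is a second order version of the Koebe estimate used in [NPZ2].

**Lemma 6.2.** *If $\Omega\subset\mathbb C^n$ is a $\mathbb C$-convex domain and $\varphi:\Delta\to\Omega$ is holomorphic, then $\kappa_\Omega(\varphi(0);\varphi''(0))\le16$.*

*Proof.* We use two facts from [APS, §2.3]. Every point outside $\Omega$ lies on a complex hyperplane missing $\Omega$, and the image of $\Omega$ under a nonzero linear functional is simply connected.

Suppose that $b=\varphi(0)+s\varphi''(0)\notin\Omega$. Choose a linear functional $l$ with $l(b)\notin l(\Omega)$. The distance $d$ from $l(\varphi(0))$ to $\partial\, l(\Omega)$ satisfies $0<d\le|s|\,|l(\varphi''(0))|$.

Write $l\circ\varphi=R\circ\omega$, where $R$ is a Riemann map of $l(\Omega)$ and $\omega:\Delta\to\Delta$ fixes $0$. By the inequalities of Koebe, Bieberbach and Schwarz, their Taylor coefficients satisfy $|R_1|\le4d$, $|R_2|\le2|R_1|$ and $|\omega_2|\le1-|\omega_1|^2$. Hence

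$$|l(\varphi''(0))|=2|R_1\omega_2+R_2\omega_1^2|\le16d,$$

so $|s|\ge1/16$. Thus $\zeta\mapsto\varphi(0)+\zeta\varphi''(0)/16$ maps $\Delta$ into $\Omega$. $\square$

The idea that boundary discs constrain every convex realization of a domain is familiar from the work of Mok and Tsai [MT]. Lemma 6.2 lets us use it without taking boundary values of the realization.

**Proposition 6.3.** *If the web is not linearizable, there is a compact set $K\subset\mathcal P$ such that no domain $U$ with $K\subset U\subset\mathcal P$ is biholomorphic to a $\mathbb C$-convex domain.*

*Proof.* Otherwise there are domains $U_k$ with $\overline D_k\subset U_k\subset\mathcal P$, and biholomorphisms $\Phi_k$ of $U_k$ onto $\mathbb C$-convex domains. Normalize them by $\Phi_k(0)=0$ and $\Phi_k'(0)=I$, and put $\Gamma_k=(\Phi_k')^{-1}\Phi_k''$. By Lemma 6.2, every holomorphic disc $\varphi$ in $U_k$ satisfies

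$$\kappa_{\mathcal P}\big(\varphi(0);\ \varphi''(0)+\Gamma_k(\varphi'(0),\varphi'(0))\big)\le16. \tag{6.2}$$

Since $\mathcal P$ is bounded, applying this to affine discs shows that the $\Gamma_k$ are locally uniformly bounded. By the equation $\Phi_k''=\Phi_k'\Gamma_k$ and Gronwall's lemma, so are $\Phi_k'$ and $(\Phi_k')^{-1}$. A subsequence of $\Phi_k$ therefore converges to a locally biholomorphic map $\Phi:\mathcal P\to\mathbb C^n$. Inequality (6.2) holds for $\Gamma_\infty=(\Phi')^{-1}\Phi''$ and all relatively compact discs in $\mathcal P$.

Regard $V_j$ as a vector field along $P\times\{0\}$, and consider the holomorphic map

$$A_j=V_j'\,V_j+\Gamma_\infty(V_j,V_j):P\to\mathbb C^n,$$

where $V_j'$ is the Jacobian of $V_j$. For some fixed $r>0$ and all $z\in P$ near $b_j$, the integral curve of $rV_j$ through $z$ maps $\overline\Delta$ into $P$. So $\kappa_{\mathcal P}((z,0);A_j)\le16/r^2$.

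The map $(h_j,w)$ sends $\mathcal P$ into the unit ball of $\mathbb C^{n-1}$. Comparing Kobayashi metrics, we get

$$|dh_j(A_j)|^2+|dw(A_j)|^2\le C(1-|h_j|^2)\qquad\text{near }b_j.$$

Thus the holomorphic functions $dh_j(A_j)$ and $dw(A_j)$ tend to zero on an open smooth piece of $\partial P$, and so they vanish on $P$. This means that $A_j$ is parallel to $V_j$. Hence $\Phi$ maps every level curve of $h_j$ in $P\times\{0\}$ into a straight line. The first two components of $\Phi(z,0)$ then linearize the web at $0$, a contradiction. $\square$

### 6.3. An explicit web

From now on let

$$H_3=(z_1+z_2)/\sqrt2,\qquad H_4=(z_1-z_2+z_1^2)/\sqrt2 .$$

The following computation is a special case of Lie's linearization test.

**Lemma 6.4.** *This web is not linearizable.*

*Proof.* Write $(x,y)=(z_1,z_2)$ and suppose that $\Phi$ linearizes the web. Since $\Phi$ straightens the coordinate lines, there are functions $a,b,A,B$ with

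$$\Phi_{xx}=(2a+A)\Phi_x,\qquad\Phi_{xy}=b\Phi_x+a\Phi_y,\qquad\Phi_{yy}=(2b-B)\Phi_y .$$

A graph $y=y(x)$ is mapped into a line exactly when $y''=Ay'+By'^2$. The lines $x+y=\text{const}$ give $B=A$. The parabolas $y=x+x^2+\text{const}$ then give $A=1/\big((1+x)(1+2x)\big)$.

Equality of the mixed third derivatives of $\Phi$ yields

$$2a_y-b_x=ab,\qquad2b_x-a_y=ab+A',\qquad b_y=b^2-bA.$$

So $a_y=ab+A'/3$ and $b_x=ab+2A'/3$. Substituting, we obtain

$$0=(b_x)_y-(b_y)_x=\tfrac23AA',$$

which is false. $\square$

**Proposition 6.5.** *For this web there is a compact set $K'\subset\mathcal P$ such that no domain $U$ with $K'\subset U\subset\mathcal P$ is a holomorphic retract of a convex domain.*

*Proof.* Suppose that $\Omega$ is convex, and that $\iota:U\to\Omega$ and $r:\Omega\to U$ are holomorphic with $r\circ\iota=\operatorname{id}$. Then $r\big(\frac12(\iota(a)+\iota(b))\big)$ is a symmetric holomorphic map $U\times U\to U$ equal to $a$ when $b=a$. If the proposition fails, we restrict such maps to $w=0$, take their $z$-components and apply Montel's theorem. This gives a symmetric holomorphic map $M:P\times P\to\overline P$ with $M(z,z)=z$.

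Fix $j$, and take coordinates $(h,s)$ near $b_j$ with $h=h_j$. Here $s$ ranges over a disc, and $h$ over the intersection $O$ of $\Delta$ with a small disc centered at $h_j(b_j)$. Put

$$F(h,s;h',s')=h_j\big(M((h,s),(h',s'))\big)\in\Delta .$$

Limits below are taken as $h$ tends to an interior point of the arc $\partial O\cap\partial\Delta$.

Since $F(h,s;h,s)=h$, the Schwarz lemma in $s'$ shows that $F(h,s;h,s')-h\to0$. By boundary uniqueness, $F(h,s;h,s')\equiv h$.

Let $\beta=\partial F/\partial h'$ at $h'=h$, so that $\partial F/\partial h=1-\beta$ there. The Schwarz lemma on $O\times O$ gives

$$|\beta|+|1-\beta|\le(1-|h|^2)\,\kappa_O(h;1)\longrightarrow1.$$

Hence $\operatorname{Im}\beta\to0$ uniformly in $s,s'$. Now $\beta$ is holomorphic in $s'$, and by symmetry it equals $\frac12$ at $s'=s$. So $\beta\to\frac12$, and therefore $\beta\equiv\frac12$. Thus $F-\frac12(h+h')$ is divisible by $(h-h')^2$.

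Write $M(z-v,z+v)=z+T_z(v)+O(|v|^3)$, with $T_z$ quadratic. We have shown that

$$\partial h_j\cdot T_z(v)-\tfrac12h_j''(v,v)\quad\text{is a multiple of}\quad(\partial h_j\cdot v)^2$$

for $z$ near $b_j$. By analytic continuation this holds for all $z\in P$. The cases $j=1,2$ give $T_z(v)=(c_1v_1^2,c_2v_2^2)$, and the case $j=3$ forces $c_1=c_2=0$. The case $j=4$ then says that $\varepsilon v_1^2$ is a multiple of $((1+2\varepsilon z_1)v_1-v_2)^2$, which is false. $\square$

### 6.4. Proof of Theorem 1.2

Take the web of §6.3, and choose $m$ so large that $D_m\supset K\cup K'$. The function $\rho_m$ is a real polynomial. By Proposition 6.1 and Theorem 2.3, the domain $D_m$ is strongly pseudoconvex, satisfies (L1)–(L4) and is a Lempert manifold.

Assertion 1 follows from Proposition 6.3 and Lemma 6.4, and assertion 2 from Proposition 6.5. Assertion 3 follows because some member of any increasing exhaustion of $D_m$ contains $K\cup K'$.

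Finally, a $C^2$-small perturbation of $\rho_m$ is still $\Gamma$-convex, and it defines a domain lying between $K\cup K'$ and $\mathcal P$. $\square$

### 6.5. A final remark

Property (L1) passes to increasing unions [JP]. So, for small $\varepsilon>0$, the polyhedron

$$\{|z_1|<1,\ \ |z_2|<1,\ \ |z_1+z_2|<\sqrt2,\ \ |z_1-z_2+\varepsilon z_1^2|<\sqrt2\}$$

is itself a Lempert domain with no $\mathbb C$-convex model, although it is convex for $\varepsilon=0$. By Propositions 6.1 and 6.3, every non-linearizable $4$-web gives such polyhedra, together with strongly pseudoconvex examples.

We do not claim that $\Gamma$-convexity of the boundary is necessary for (L1)–(L4). We also do not know whether conditions (a)–(d) of Theorem 2.3 hold automatically when $D$ is simply connected.
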